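\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\sn}{\mathsf n}
\newcommand{\sj}{\mathsf j}
\newcommand{\eps}{\epsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{The nonlinear Vlasov--Poisson--Fokker--Planck equations\\ in a uniform magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove nonlinear Landau damping and enhanced dissipation near the Maxwellian for the Vlasov--Poisson--Fokker--Planck equations on $\T^3\times\R^3$ with a uniform magnetic field and collision frequency $\nu\ll1$. Sobolev perturbations of size $\nu^\gamma$ are allowed for every $\gamma>1/3$, and $1/3$ is the threshold exponent of the unmagnetized problem. Modes varying along the field are Landau damped uniformly in $\nu$ and relax on the time-scale $\nu^{-1/3}$. The transverse modes, which carry the Bernstein waves, relax on the time-scale $\nu^{-1}$. Without collisions, we show that the linear dynamics of a perturbation of size $\eps$ persist up to time $\eps^{-1+\kappa}$ for every $\kappa>0$. The transverse modes outlive their nonlinear time-scale, and we do not propagate their regularity. Instead, we use entropy and velocity averaging to show that Landau damping is stable on a rough transverse background.
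\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns a single-species plasma in a periodic box, subject to a constant magnetic field in the direction $e_3$. We write the distribution function as $F=\mu+h\ge0$, where $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\int h\,dx\,dv=0$. The perturbation solves
\begin{equation}\label{eq}
\left\{\begin{aligned}
&\partial_th+v\cdot\nabla_xh+(E+\omega_c\,v\times e_3)\cdot\nabla_vh+E\cdot\nabla_v\mu=\nu\nabla_v\cdot(\nabla_vh+vh),\\
&E=-\nabla_x\phi,\qquad -\Delta_x\phi=\rho=\int_{\R^3}h\,dv,\qquad h(0)=h_{in}.
\end{aligned}\right.
\end{equation}
The cyclotron frequency $\omega_c>0$ is arbitrary and fixed, the collision frequency $\nu\ge0$ is small, and the other physical constants are set to one. We write $x=(x_\perp,z)$, denote by $\bar g$ the average of $g$ in $z$, and put $g_{\neq}=g-\bar g$.

Without a magnetic field the theory is well developed. Nonlinear Landau damping for $\nu=0$ was proved by Mouhot and Villani \cite{MV}; see also \cite{BMM}. For weak collisions, Sobolev perturbations of size $O(\nu^{1/3})$ undergo uniform Landau damping and enhanced dissipation. This is due to Bedrossian \cite{B17} for Fokker--Planck collisions and to Chaturvedi, Luk and Nguyen \cite{CLN} for the Landau operator. Gevrey data are treated in \cite{BZZ1,BZZ2} and rough data in \cite{ZZ1}. All these works use the fact that every nonzero spatial mode is damped.

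This fails in a magnetic field, as Bernstein \cite{Ber} discovered. Bedrossian and Wang \cite{BW} analyzed the linearization of \eqref{eq}. For $\nu=0$ they proved that $\rho_{\neq}$ is Landau damped, while $\bar\rho$ is a sum of undamped Bernstein modes. For $0<\nu\ll1$ they proved uniform Landau damping of $\rho_{\neq}$ with the additional factor $e^{-c\nu^{1/3}t}$, and relaxation of the whole solution at the rate $\nu$. Charles, Despr\'es, Rege and Weder \cite{CDRW} later obtained the Bernstein expansion for data of finite energy. See also \cite{Kar} for the linear magnetized Fokker--Planck equation, and \cite{Ma} for cyclotron damping in a reduced Vlasov--Maxwell model. We know of no earlier nonlinear version of the theorems of \cite{BW}.

The obstacle is the transverse field $\bar E$. For data of size $\eps$, it remains of size $\eps$ for a time $\nu^{-1}$, so a perturbative argument asks for $\eps\ll\nu$. For larger data the transverse dynamics become nonlinear at time $\eps^{-1}$, long before collisions act on them, and one cannot expect their Sobolev norms to stay small.

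Our first theorem covers the times before this happens and includes the case $\nu=0$. We use the norms
\[
\|g\|_\mu^2=\int\frac{|g|^2}{\mu}\,dx\,dv,\qquad \|g\|_{H^n_\mu}^2=\sum_{|\alpha|\le n}\|\partial_{x,v}^\alpha g\|_\mu^2 .
\]

\begin{theorem}[Dynamics before the nonlinear time-scale]\label{T1}
Let $\kappa\in(0,1)$ and $\sigma\ge0$, and let $n\ge\max(28/\kappa,2\sigma+2)$ be even. There are $\eps_0,\nu_0>0$ such that, if $0\le\nu\le\nu_0$ and $\eps:=\|h_{in}\|_{H^n_\mu}\le\eps_0$, then the solution of \eqref{eq} exists for $t\le\min(\eps^{-1+\kappa},\nu^{-1})$ and satisfies there:
\begin{itemize}
\item Landau damping of the $z$-dependent modes,
\begin{equation}\label{T1a}
\|\br{\nabla_x,t\partial_z}^\sigma\rho_{\neq}(t)\|_{L^2}+\|\br v^4h_{\neq}(t)\|_{L^2}\lesssim\eps\,e^{-\nu^{1/3}t/4};
\end{equation}
\item persistence of the linear dynamics: if $h^L$ solves the linearized equations with the same data, then
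\begin{equation}\label{T1b}
\|\br{\nabla_x}^nh(t)\|_\mu\lesssim\eps,\qquad \|h(t)-h^L(t)\|_\mu\lesssim\eps^{1+\kappa/2}.
\end{equation}
\end{itemize}
\end{theorem}

The main result is global in time.

\begin{theorem}[Global collisional dynamics]\label{T2}
Let $\gamma>1/3$ and $\sigma\ge0$. There are $n\in\mathbb N$ and $\nu_0,c>0$ such that, if $0<\nu\le\nu_0$ and
\[
\eps:=\|h_{in}\|_{H^n_\mu}\le\nu^\gamma,
\]
then the solution of \eqref{eq} is global and satisfies, for all $t\ge0$:
\begin{itemize}
\item collisional relaxation,
\begin{equation}\label{T2a}
\|\br vh(t)\|_{L^2}+\|E(t)\|_{L^2}\lesssim\eps\,e^{-c\nu t};
\end{equation}
\item uniform Landau damping and enhanced dissipation,
\begin{equation}\label{T2b}
\|\br{\nabla_x,t\partial_z}^\sigma\rho_{\neq}(t)\|_{L^2}+\|\br v^2h_{\neq}(t)\|_{L^2}\lesssim\eps\,e^{-\nu^{1/3}t/10}.
\end{equation}
\end{itemize}
The implicit constants in both theorems are independent of $\nu$, $\eps$ and $t$.
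\end{theorem}

\begin{remark}
Estimates \eqref{T2a} and \eqref{T2b} are the nonlinear counterparts of the two parts of \cite[Theorem 2]{BW}. Theorem \ref{T1} with $\nu=0$ plays the same role for \cite[Theorem 1]{BW} near the Maxwellian, since $\bar h^L$ is then the solution carrying the Bernstein modes. Compared with the linear theory, we lose derivatives, we assume Gaussian localization throughout, and \eqref{T2a} is measured in a weaker norm.
\end{remark}

\begin{remark}
Data of the form $g(z,v_3)e^{-|v_\perp|^2/2}$ do not feel the magnetic field, so \eqref{eq} contains the one-dimensional unmagnetized problem. There the exponent $1/3$ is the limit set by plasma echoes. Zhao and Zi \cite{ZZ2} prove Sobolev norm inflation from data of size $\nu^{1/3}|\log\nu|^p$ for Landau collisions, and they state the same for the present operator in their Remark 1.3. Thus the undamped modes cost nothing in the exponent. We prove no instability here. Because we allow a loss of derivatives, \cite{ZZ2} does not formally exclude smaller $\gamma$ in Theorem \ref{T2}.
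\end{remark}

\begin{remark}
We do not reach the endpoint $\eps\le\eps_0\nu^{1/3}$. At that size, the transverse nonlinear time $\eps^{-1}$ and the enhanced dissipation time $\nu^{-1/3}$ are comparable. The collisionless problem beyond time $\eps^{-1}$ is also left open.
\end{remark}

We now describe the proof. The field $\bar E$ does not affect the motion along the magnetic field, so we include it in the linear propagator (\S\ref{S2}). Theorem \ref{T1} is proved in \S\ref{S3} with commuting vector fields as in \cite{CLN}, Guo's weight $e^\phi$ \cite{Guo}, and a Schur test for echoes as in \cite{BMM}. If $\gamma>1/3$, it applies until $h_{\neq}$ is smaller than every power of $\nu$.

The main difficulty is to show that $h_{\neq}$ does not grow back (\S\ref{S4}). At that stage $\bar h$ is smooth in $v_3$, but in the transverse variables it is known to be small only in spaces close to $L^2$, by entropy. The term $E_{\neq}\cdot\nabla_v\bar h$ then produces a response of relative size $\eps\nu^{-1/2}$ in the distribution function, which is large. However, velocity averaging gains a factor $\nu^{1/6}$ in the density. The Volterra equation is therefore perturbed only by about $\eps\nu^{-1/3}$.

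\subsection{Notation}

The torus carries its normalized measure, and $\|\cdot\|$ is the $L^2$ norm in $x$ or in $(x,v)$. We put $\br\xi=(1+|\xi|^2)^{1/2}$, $\rho[g]=\int g\,dv$ and $E[\varrho]=-\nabla(-\Delta)^{-1}\varrho$. The Fourier coefficients in $x$ are $g_k$, $k\in\Z^3$, and $\hat g(k,\eta)$ is the transform in $(x,v)$. The partial transform in $(z,v_3)$ is $\tilde g(\ell,\eta)$, with $(\ell,\eta)\in\Z\times\R$. It is a function of $(x_\perp,v_\perp)$, which we measure by
\[
|f|_\perp=\|\br{v_\perp}^2f\|_{L^2(\T^2\times\R^2)}.
\]
For a function of $x$ alone we write $\tilde\varrho(\ell)$. Constants may depend on $\omega_c$ and on the fixed exponents, and $\nu$ is always small.

Let $Mv=\omega_cv\times e_3-\nu v$. For a field $U(t,x)$, set
\[
\cP_Ug=\partial_tg+v\cdot\nabla_xg+\nabla_v\cdot\big((U+Mv)g\big)-\nu\Delta_vg .
\]
Then \eqref{eq} reads $\cP_EF=0$, or $\cP_Eh=-E\cdot\nabla_v\mu$. The propagator $S(t,s)$ of $\cP_U$ preserves positivity and is a contraction on $L^1$. Finally, let
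\[
\Theta(t)=\int_0^te^{rM}dr,\qquad \theta(t)=\int_0^te^{-\nu r}dr .
\]
Local well-posedness in $H^n_\mu$ follows from the usual energy method, and the solution continues as long as this norm stays bounded. We therefore give only a priori estimates.

\section{Linear estimates in a transverse electric field}\label{S2}

\subsection{Passive transport}

Let $W=\br v^m$. If $\cP_Ug=\nabla_v\cdot Q$ (with $Q=0$ when $\nu=0$), then integration by parts gives
\begin{equation}\label{wen}
\frac d{dt}\|Wg\|^2+\nu\|W\nabla_vg\|^2\le C_m(\|U\|_\infty+\nu)\|Wg\|^2+C_m\nu^{-1}\|WQ\|^2 .
\end{equation}
We call $U$ \emph{admissible} on $[t_0,T]$ if
\[
U=(U_1,U_2,0)(t,x_\perp),\qquad \|U\|_\infty\le\nu^{1/3}+(T-t_0)^{-1}.
\]
In this case $\cP_U$ splits into a transverse part, with propagator $S_\perp$, and a parallel part, which is solved by the Fourier transform. With $\tau=t-s$,
\begin{equation}\label{split}
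\widetilde{S(t,s)g}(\ell,\eta)=\exp\Big(-\nu\int_0^\tau\eta_r^2\,dr\Big)\,S_\perp(t,s)\tilde g(\ell,\eta_\tau),\qquad \eta_r=e^{-\nu r}\eta+\ell\theta(r).
\end{equation}

\begin{lemma}\label{Lpass}
Let $U$ be admissible, $t_0\le s\le t\le T$ and $\bar g=0$. Then
\begin{align}
\|\widetilde{\rho[S(t,s)g]}(\ell)\|_{L^2(\T^2)}&\lesssim e^{-2\nu^{1/3}\tau}\,|\tilde g(\ell,\ell\theta(\tau))|_\perp,\label{p1}\\
\|\br v^2S(t,s)g\|&\lesssim e^{-2\nu^{1/3}\tau}\|\br v^4g\|.\label{p2}
\end{align}
If $\nu>0$ and $\cP_Ug=\nabla_v\cdot Q$ with $\bar g=0$ and $\bar Q=0$, then
\begin{equation}\label{p3}
\|e^{\nu^{1/3}(t-t_0)}\br v^2g\|_{(L^2_t\cap L^\infty_t)L^2}\lesssim\nu^{-1}\Big(\|\br v^4g(t_0)\|+\|e^{\nu^{1/3}(t-t_0)}\br v^4Q\|_{L^2_tL^2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\eta_r=\eta+(\ell-\nu\eta)\theta(r)$. For $\nu\tau\le1$ we have $\theta'\approx1$ on $[0,\tau]$, and so
\[
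\int_0^\tau\eta_r^2\,dr\gtrsim\tau\eta^2+\tau^3(\ell-\nu\eta)^2\gtrsim\ell^2\tau^3 .
\]
Cut a general interval into pieces whose length is a large multiple of $\nu^{-1/3}$. It follows that, for $\ell\ne0$ and every fixed $A$, the exponential in \eqref{split} is $\lesssim_Ae^{-A\nu^{1/3}\tau}$.

By \eqref{wen} and its two-dimensional version, $S$ and $S_\perp$ have norm $\lesssim e^{C\nu^{1/3}\tau}$ on polynomially weighted $L^2$ spaces. Taking $\eta=0$ and $A$ large gives \eqref{p1}. Plancherel's theorem gives $\|Sg\|\lesssim_Ae^{-A\nu^{1/3}\tau}\|g\|$ for every $A$. Then \eqref{p2} follows from $\|\br v^2Sg\|^2\le\|Sg\|\,\|\br v^4Sg\|$.

For \eqref{p3}, cut $Q$ into pieces supported on unit time intervals. Estimate the solution driven by each piece by \eqref{wen} on its own interval, which costs $\nu^{-1/2}$, and by \eqref{p2} afterwards. Summing by Young's inequality costs a further $\nu^{-1/3}$.
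\end{proof}

\subsection{The Volterra equation}

For $\varrho(t,x)$ with $\bar\varrho=0$, define
\[
\cK\varrho(t)=-\int_{t_0}^t\rho\Big[S(t,s)\big(E[\varrho(s)]\cdot\nabla_v\mu\big)\Big]ds .
\]

\begin{lemma}\label{LVolt}
Let $w=e^{a\nu^{1/3}t}|\br t\partial_z|^N$ with $a\in\{0,1\}$ and $N\ge0$. If $U$ is admissible and $\nu+\|U\|_\infty$ is small depending on $N$, then
\[
\|w\varrho\|_{L^2([t_0,T]\times\T^3)}\lesssim\|w(1-\cK)\varrho\|_{L^2([t_0,T]\times\T^3)} .
\]
\end{lemma}

\begin{proof}
The ratio $w(t)/w(s)$ is $\lesssim e^{\nu^{1/3}\tau}\br\tau^N$.

Let $\cK^0$ be the operator obtained for $U=0$ and $\nu=0$. It is the one studied in \cite{BW}, and we give a short direct proof of its stability. Since $v\cdot\nabla_x(e^{ik\cdot x}\mu)=-ik\cdot\nabla_v(e^{ik\cdot x}\mu)$, the operator $\cK^0$ acts on the mode $k$ by convolution with
\[
K(\tau)=|k|^{-2}\partial_\tau e^{-|\xi(\tau)|^2/2},\qquad \xi=\Theta^Tk,\qquad|\xi|^2=k_3^2\tau^2+2\omega_c^{-2}|k_\perp|^2(1-\cos\omega_c\tau).
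\]
As $|\xi'|=|k|$ and $k_3\neq0$, we have $|K|\lesssim|k|^{-1}e^{-\tau^2/4}$. A Neumann series therefore inverts $1-\cK^0$ for large $k$.

For the finitely many remaining $k$, write $e^{-|\xi|^2/2}=\int e^{iy\tau}m(y)\,dy$. The function $m$ is even and strictly positive. Indeed, it is the convolution of a Gaussian with an even probability measure, because $e^{b\cos\omega_c\tau}$ has nonnegative Fourier coefficients for $b\ge0$. The Laplace transform of $K$ satisfies
\[
\zeta\big(1-\mathcal L[K](\zeta)\big)=\zeta+|k|^{-2}\int\frac{y^2m(y)}{\zeta-iy}\,dy,\qquad \operatorname{Re}\zeta>0 .
\]
The real part of the right side is positive. At $\zeta=iy\ne0$ its boundary value is $\pi|k|^{-2}y^2m(y)>0$. Also, $1-\mathcal L[K](0)=1+|k|^{-2}$. Since $\mathcal L[K]$ is entire and tends to zero at infinity in $\operatorname{Re}\zeta\ge-1$, the function $1-\mathcal L[K]$ has no zero in some half-plane $\operatorname{Re}\zeta\ge-c$. By the Paley--Wiener theorem, the resolvent kernel then lies in $L^1(e^{c\tau}d\tau)$. This proves the lemma for $\cK^0$.

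It remains to show that $w(\cK-\cK^0)w^{-1}$ is small. By \eqref{p1}, the kernel of $w\cK w^{-1}$, applied to a function $\varrho(x)$, has norm
\[
\lesssim\br\tau^Ne^{-\nu^{1/3}\tau}e^{-\theta(\tau)^2/4}\|E[\varrho]\|\lesssim\br\tau^{-2}\|E[\varrho]\| .
\]
Here we used that $\theta(\tau)\approx\tau$ if $\nu\tau\le1$, and $\nu^{1/3}\tau\ge\tau^{2/3}$ otherwise. The same bound holds for $\cK^0$. Hence lags $\tau>R$ and input frequencies $|k|>R$ contribute $O(1/R)$ to the operator norm.

For $\tau\le R$ and $|k|\le R$, let $g^0$ be the evolution of $E[\varrho]\cdot\nabla_v\mu$ with $U=0$ and $\nu=0$. Then $\|\br v^2\cP_Ug^0\|\le C_R(\nu+\|U\|_\infty)\|\varrho\|$. By Duhamel's formula and \eqref{wen}, the two kernels differ by at most $C_R(\nu+\|U\|_\infty)$ in this range. Choose $R$ large, and then $\nu+\|U\|_\infty$ small.
\end{proof}

\section{Dynamics before the nonlinear time-scale}\label{S3}

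In this section we prove Theorem \ref{T1}. Throughout, $t\le T\le\min(\eps^{-1+\kappa},\nu^{-1})$.

\subsection{Vector fields}

The fields $Z_i=e^{tM}e_i\cdot\nabla_v+\Theta(t)e_i\cdot\nabla_x$ commute with $\cP_0$, $\nabla_x$ and $\nabla_v$. In particular $Z_3=e^{-\nu t}\partial_{v_3}+\theta(t)\partial_z$. The matrices $e^{\pm tM}$ are bounded, and so is the transverse block of $\Theta$, because of the gyration. Set
\[
\|g\|_s^2=\sum_{|\alpha|+|\beta|\le s}\|\partial_x^\alpha Z^\beta g\|_\mu^2,\qquad\lambda_k=\br{k,tk_3}.
\]
On the mode $k$ we have $Z=e^{tM^T}e^{-i\xi\cdot v}\nabla_ve^{i\xi\cdot v}$ for some $\xi=\xi(t,k)\in\R^3$. An expansion in Hermite functions therefore shows that $\|g\|_s\approx\|\Lambda^sg\|_\mu$, where
\[
\Lambda^2=\br k^2+e^{-i\xi\cdot v}\mathcal Ne^{i\xi\cdot v},\qquad \mathcal N=-\nabla_v\cdot(\nabla_v+v).
\]
The operator $\Lambda$ is positive, is self-adjoint for $\|\cdot\|_\mu$, and commutes with $\nabla_x$. We may thus interpolate between powers of $\Lambda$ and of $\br{\nabla_x}$.

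Let $a_k=1$ if $k_3=0$, and $a_k=\br t$ otherwise, so that $a_k\le\min(\lambda_k,\br t)$. Express $\nabla_v$ through $Z$ and $\nabla_x$, and note that $E_k$ is transverse when $k_3=0$. This gives
\begin{equation}\label{v1}
\|\nabla_vg\|_s\lesssim\br t\|g\|_{s+1},\qquad\|E_k\cdot\nabla_vg\|_s\lesssim a_k|E_k|\,\|g\|_{s+1}.
\end{equation}
Integrating $\partial_x^\alpha Z^\beta h$ in $v$, and using $\sum_{k\ne0}|k|^{-4}<\infty$, we also get
\begin{equation}\label{v2}
\lambda_k^s|\rho_k|\lesssim\|h_k\|_s,\qquad\sum_k\lambda_k^s|E_k|\lesssim\|h\|_{s+1},\qquad\sum_k\|h_k\|_1\lesssim\|h\|_3 .
\end{equation}

Define
\[
X=\|\br{\nabla_x}^nh\|_\mu,\qquad Y=\|h\|_n,\qquad\cR=\||\br t\partial_z|^{n-1}\rho_{\neq}\|_{L^2([0,T]\times\T^3)} .
\]
For a large constant $B$, we assume on $[0,T]$ that
\begin{equation}\label{boot}
X\le B\eps,\qquad\cR\le B\eps,\qquad Y\le B^2\eps\br t^2 .
\end{equation}
We will improve each bound when $\eps$ is small depending on $B$. By interpolation and $n\ge28/\kappa$,
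\begin{equation}\label{low}
\|h(t)\|_s\lesssim_B\eps\br t^{2s/n}\quad(0\le s\le n),\qquad\br T\|h(t)\|_7\lesssim_B\eps^{\kappa/2}.
\end{equation}
The continuity equation and Sobolev embedding give $\|(\phi,\partial_t\phi,E)\|_\infty\lesssim X$. In particular, $\bar E$ is admissible on $[0,T]$.

\subsection{Energy estimates}

The weight $e^\phi/\mu$ is annihilated by $v\cdot\nabla_x+(E+\omega_cv\times e_3)\cdot\nabla_v$, and the collision operator is dissipative in $\|\cdot\|_\mu$. Hence
\begin{equation}\label{guo}
\frac d{dt}\|e^{\phi/2}g\|_\mu^2\le\|\partial_t\phi\|_\infty\|e^{\phi/2}g\|_\mu^2+2\int g\,(\cP_Eg)\,\frac{e^\phi}\mu\,dx\,dv .
\end{equation}

\begin{lemma}\label{Len}
Under \eqref{boot}, we have $X\le C\eps$ and $Y\le CB\eps\br t^{3/2}$, with $C$ independent of $B$.
\end{lemma}

\begin{proof}
For $D=\partial_x^\alpha Z^\beta$ of order at most $n$,
\[
\cP_EDh=-D(E\cdot\nabla_v\mu)-[D,E\cdot\nabla_v]h .
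\]
The first term has norm $\lesssim e_n:=\|\lambda_k^nE_k\|_{\ell^2}$. Moreover
\[
e_n\lesssim X+\br t\||\br t\partial_z|^{n-1}\rho_{\neq}\|,\qquad\text{so}\qquad\int_0^te_n\,ds\lesssim B\eps\br t^{3/2}.
\]
By \eqref{v1}, the mode $k$ of the commutator is bounded by
\[
\sum_{j=1}^n\sum_{k'}a_{k'}\lambda_{k'}^j|E_{k'}|\,\|h_{k-k'}\|_{n+1-j}\lesssim\sum_{k'}a_{k'}|E_{k'}|\big(\lambda_{k'}\|h_{k-k'}\|_n+\lambda_{k'}^n\|h_{k-k'}\|_1\big).
\]
By Young's inequality and \eqref{v2}, the commutator has norm $\lesssim\|h\|_3Y+\br t\|h\|_3e_n$. The bound on $Y$ now follows from \eqref{guo}, \eqref{low} and Gr\"onwall's inequality.

Next take $D=\partial_x^\alpha$, and let $\sj=\int vh\,dv$. The linear term contributes $2\int e^\phi DE\cdot D\sj\,dx$ to \eqref{guo}. The continuity equation gives $\frac d{dt}\|DE\|^2=-2\int DE\cdot D\sj\,dx$. These two terms cancel up to $O(X^3)$.

In the commutator, $\lambda_{k'}^j$ is now replaced by $|k'|^j$, and $\|h_{k-k'}\|_{n+1-j}$ by $\br{k-k'}^{n-j}\|h_{k-k'}\|_1$. By \eqref{v2}, we have $a_k|k|^n|E_k|\lesssim|k|^{n-1}\|h_k\|_1$. So the commutator has norm
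\[
\lesssim\|h\|_3\|\br{\nabla_x}^{n-1}h\|_1\lesssim\|h\|_3X^{1-1/n}Y^{1/n}\lesssim_B\eps^2\br t^{8/n}.
\]
Therefore
\[
\frac d{dt}\sum_{|\alpha|\le n}\big(\|e^{\phi/2}\partial_x^\alpha h\|_\mu^2+\|\partial_x^\alpha E\|^2\big)\lesssim_B\eps^3\br t^{8/n},
\]
and integration gives $X^2\le C\eps^2+C_B\eps^{2+\kappa/2}$.
\end{proof}

\subsection{Landau damping modes}

From now on, $S$ and $\cK$ are taken with $U=\bar E$. The $z$-dependent part of the solution satisfies
\begin{equation}\label{hneq}
\cP_{\bar E}h_{\neq}=-E_{\neq}\cdot\nabla_v\mu-(E_{\neq}\cdot\nabla_vh)_{\neq}.
\end{equation}

\begin{lemma}\label{Lrho}
Under \eqref{boot}, we have $\cR+\|e^{\nu^{1/3}t}\rho_{\neq}\|_{L^2([0,T]\times\T^3)}\le C\eps$, with $C$ independent of $B$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{LVolt} with $(a,N)=(0,n-1)$ and with $(a,N)=(1,0)$. By \eqref{hneq},
\[
(1-\cK)\rho_{\neq}=\varrho_0+\varrho_1,
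\]
where $\varrho_0=\rho[S(t,0)(h_{in})_{\neq}]$ and $\varrho_1$ comes from the last term of \eqref{hneq}. By \eqref{p1} and the change of variable $\eta=\ell\theta(t)$, we have $\|w\varrho_0\|_{L^2_{t,x}}\lesssim\eps$. For $j\ne0$, \eqref{p1} also gives
\[
\|\tilde\varrho_1(t,j)\|\lesssim\sum_{\ell\ne0}\int_0^te^{-2\nu^{1/3}(t-s)}\big|\tilde E(s,\ell)\cdot\widetilde{\nabla_vh}\big(s,j-\ell,j\theta(t-s)\big)\big|_\perp ds .
\]
At the frequency $(j-\ell,j\theta(t-s))$, the symbol of $-iZ_3(s)$ equals $\zeta:=j\theta(t)-\ell\theta(s)$. We distribute the weight using
\[
(|j|\br t)^N\lesssim(|\ell|\br s)^N+\br{j-\ell,\zeta}^N .
\]
The second term is needed only when $(a,N)=(0,n-1)$.

For the first term, place $\tilde E$ in $L^2_{x_\perp}$. By Sobolev embedding in $x_\perp$, \eqref{v1} and \eqref{low},
\[
\big\|\br{v_\perp}^2\widetilde{\nabla_vh}\big(s,j-\ell,j\theta(t-s)\big)\big\|_{L^\infty_{x_\perp}L^2_{v_\perp}}\lesssim\frac{\br s\|h(s)\|_7}{\br{j-\ell}^2\br\zeta^2}\lesssim_B\frac{\eps^{\kappa/2}}{\br{j-\ell}^2\br\zeta^2}.
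\]
Since $j,\ell\ne0$ and $\theta'\approx1$, both $\sum_\ell\int ds$ and $\sum_j\int dt$ of $\br{j-\ell}^{-2}\br\zeta^{-2}$ are bounded. By Schur's test, this term contributes at most $C_B\eps^{\kappa/2}\|w\rho_{\neq}\|_{L^2_{t,x}}$, which is absorbed.

For the second term, place $\tilde E$ in $L^\infty_{x_\perp}$. Use Minkowski's inequality in $(s,\ell)$, the change of variable $t\mapsto j\theta(t-s)$, and Plancherel's theorem. By \eqref{v1} and \eqref{v2}, the contribution is
\[
\lesssim\int_0^T\sum_{k_3\ne0}|E_k(s)|\,\br sY(s)\,ds\lesssim\int_0^T\br s^{2-n}Y(s)^2\,ds\lesssim_B\eps^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For $B$ large, Lemmas \ref{Len} and \ref{Lrho} improve \eqref{boot}. Hence \eqref{boot} holds on the whole interval.

Let $f$ be the right side of \eqref{hneq}. Then $\|\br v^4f\|\lesssim(1+\br t\|h\|_3)\|\rho_{\neq}\|\lesssim\|\rho_{\neq}\|$. By H\"older's inequality and Lemma \ref{Lrho},
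\[
\int_0^Te^{\nu^{1/3}s/2}\|\rho_{\neq}\|\,ds\lesssim\|e^{\nu^{1/3}s}\rho_{\neq}\|_{L^2_{s,x}}^{1/2}\,\|\br s^2\rho_{\neq}\|_{L^2_{s,x}}^{1/2}\lesssim\eps .
\]
So \eqref{p2} gives $\|\rho_{\neq}\|+\|\br v^2h_{\neq}\|\lesssim\eps e^{-\nu^{1/3}t/2}$. Interpolate this with $\|\br v^6h\|\lesssim\eps$ and with $\|\lambda_k^n\rho_k\|_{\ell^2}\lesssim\eps\br t^2$. Since $\lambda_k\ge\br t$ for $k_3\ne0$ and $\sigma\le n/2-1$, we obtain \eqref{T1a}.

Finally, by the cancellation in Lemma \ref{Len}, the linearized flow does not increase $\|g\|_\mu^2+\|E[\rho[g]]\|^2$. The difference $h-h^L$ solves the linearized equation with source $-E\cdot\nabla_vh$. This source has zero density and norm $\lesssim\|h\|_2\|h\|_1\lesssim\eps^2\br t^{6/n}$. Integrating in time gives \eqref{T1b}.
\end{proof}

\section{Global collisional dynamics}\label{S4}

In this section $\nu>0$. We use two averaging lemmas, which are proved in Appendix \ref{App}.

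\subsection{Pointwise bounds}

The maximum principle alone allows $F$ to grow like $e^{3\nu t}$. We remove this growth by a kinetic version of Nash's argument \cite{Nash}.

\begin{lemma}\label{Lpt}
Let $U(t,x)$ be any field with $\|U\|_\infty\le1$, and let $|g|\le\mu^{1/2}$. Then, for every $m$ and all $t\ge s$,
\[
|S(t,s)g|\le C_m\br{\nu v}^{-m}.
\]
\end{lemma}

\begin{proof}
We first show that $S(s+\frac1{2\nu},s)$ is bounded from $L^1$ to $L^2$, uniformly in $\nu$. Let $\cP_Uf=0$ with $\|f(s)\|_{L^1}\le1$, and put $y=e^{-3\nu(t-s)}\|f\|^2$. On $[s,s+\nu^{-1}]$ we have $y\approx\|f\|^2$ and $y'\le-c\nu\|\nabla_vf\|^2$.

Apply Lemma \ref{Lhyp} with $Q=\nu\nabla_vf-Uf$, and use $|\hat f|\le1$ on $\Omega_R$. For $R$ large and $|I|\ge8R^{-2}$, this gives
\[
\int_I\|f\|^2\lesssim R^{-2}\int_I\|\nabla_vf\|^2+R^{12}|I| .
\]
Suppose that $A\le y\le2A$ on $I$, with $A$ large, and take $R$ to be a small multiple of $A^{1/12}$. Then either $|I|<8R^{-2}$, or
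\[
R^2A|I|\lesssim\int_I\|\nabla_vf\|^2\lesssim A/\nu .
\]
In both cases $|I|\lesssim\nu^{-1}A^{-1/6}$. Summing over dyadic $A$ shows that $y\lesssim1$ at time $s+\frac1{2\nu}$.

Reverse time in the adjoint equation, reflect $x$, and remove a factor $e^{3\nu t}$. The result has the same form as $\cP_Uf=0$, with $-M$ in place of $M$. The same argument applies to it. By duality, $S(s+\nu^{-1},s)$ is uniformly bounded from $L^1$ to $L^\infty$. Together with the $L^1$ contraction, and the maximum principle for $t-s\le\nu^{-1}$, this gives $|S(t,s)g|\le C$ for all $t\ge s$.

Finally, for $m\ge6$ and $|v|\ge4m/\nu$,
\[
\cP_U|v|^{-m}\ge|v|^{-m}\big(\nu(m-3)-m|v|^{-1}-\nu m^2|v|^{-2}\big)\ge0 .
\]
Comparison with $C_m(\nu|v|)^{-m}$ in this region finishes the proof.
\end{proof}

\subsection{Collisional relaxation via entropy}

Let $\Gamma=\nabla_vF+vF$, and set
\[
\cH=\int\Big(F\log\frac F\mu-F+\mu\Big)dx\,dv+\frac12\|E\|^2,\qquad d(t,x)=\int\frac{|\Gamma|^2}F\,dv,\qquad\cD=\int d\,dx .
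\]
The magnetic force does no work, so the usual identity $\cH'=-\nu\cD$ holds. Also $\cH(0)\lesssim\eps^2$, since $a\log a-a+1\le(a-1)^2$. The next proof combines the hydrodynamic equations, as in \cite{BW}, with a time-averaged Poincar\'e inequality in the spirit of \cite{AAMN}.

\begin{lemma}\label{Lent}
Suppose that $\eps\le1$ and $\|E\|_\infty\le\nu^{1/3}$ on $[0,T]$. Then, on $[0,T]$,
\[
F\lesssim_m\br{\nu v}^{-m},\qquad\int|v|^2F\,dx\,dv\lesssim1,\qquad\|\br vh\|^2+\|E\|^2\lesssim\cH\lesssim\eps^2e^{-2c\nu t}.
\]
\end{lemma}

\begin{proof}
The first bound is Lemma \ref{Lpt}, since $F(0)\lesssim\mu^{1/2}$ by Sobolev embedding. Let
\[
\Phi=F\log(F/\mu)-F+\mu\ge(\sqrt F-\sqrt\mu)^2 .
\]
Where $F\le e^2\mu^{1/2}$, we have $h^2\lesssim\mu^{1/2}\Phi$. Elsewhere $\Phi\gtrsim\br v^2F\gtrsim\br v^2h^2$, because $F$ is bounded. This proves the moment bound and $\|\br vh\|^2\lesssim\cH$.

It remains to show that $\int_I\cH\lesssim\int_I\cD$ on unit intervals $I$. Indeed, this gives $\cH(t)-\cH(t+1)\gtrsim\nu\cH(t+1)$.

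\emph{Step 1: $\cH\lesssim\cD+\|h\|^2$.} Let $\sn=1+\rho$. At each $x$, the Csisz\'ar--Kullback inequality and the logarithmic Sobolev inequality \cite{Gro} state that
\begin{equation}\label{lsi}
\sn^{-1}\|F-\sn\mu\|_{L^1_v}^2\le2\int F\log\frac F{\sn\mu}\,dv\le d .
\end{equation}
Testing $h=\rho\mu+(F-\sn\mu)$ against $\mu$ gives $\rho^2\lesssim\|h\|_{L^2_v}^2+\sn d$. Next, $\int|v|^2F\,dv=3\sn+\int v\cdot\Gamma\,dv$ and $F$ is bounded, so
\[
\sn^{5/3}\lesssim\int|v|^2F\,dv\lesssim\sn+d .
\]
Where $\sn>2$, the bound on $\rho^2$ implies $\sn\lesssim\|h\|_{L^2_v}^2+d$. Consequently
\[
\int_{\sn\le2}\rho^2\,dx+\int_{\sn>2}\sn^{5/3}\,dx\lesssim\cD+\|h\|^2 .
\]
The left side controls $\int(\sn\log\sn-\sn+1)\,dx$. It also controls $\|E\|^2\lesssim\|\rho\|_{L^{5/3}}^2$, because $\int\sn^{5/3}\,dx\lesssim1$. The rest of $\cH$ is bounded by \eqref{lsi}.

\emph{Step 2: low frequencies.} With $\sj=\int vF\,dv=\int\Gamma\,dv$, the hydrodynamic equations are
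\[
\partial_t\rho+\nabla\cdot\sj=0,\qquad\partial_t\sj+\nabla\rho-E=\rho E+M\sj-\nabla\cdot\int v\otimes\Gamma\,dv .
\]
We have $\|\br v\Gamma\|_{L^1}\lesssim\cD^{1/2}$ and $\|\rho E\|_{L^1}\lesssim\nu^{1/3}\cH^{1/2}$. On the mode $k\ne0$, the term $\nabla\rho-E$ equals $ik(1+|k|^{-2})\rho_k$. Testing the second equation against a bump function on $I$ bounds a time average of $\rho_k$. The first equation bounds the oscillation of $\rho_k$ on $I$. Finally, \eqref{lsi} gives $|\hat h(k,\eta)|\le|\rho_k|+\cD^{1/2}$. Altogether, for each $k$,
\[
\int_I\sup_\eta|\hat h(k,\eta)|^2\lesssim_k\int_I(\cD+\nu^{2/3}\cH).
\]

\emph{Step 3: high frequencies.} Apply Lemma \ref{Lhyp} to $h$, with $Q=\nu\nabla_vh-EF$. Since $\nabla_vh=\Gamma-vh$ and $F$ is bounded, $\|\nabla_vh\|^2+\|Q\|^2\lesssim\cD+\cH$. With Steps 1 and 2, we obtain
\[
\int_I\cH\le CR^{-2}\int_I\cH+C_R\int_I(\cD+\nu^{2/3}\cH).
\]
Choose $R$ large, and then $\nu$ small.
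\end{proof}

\subsection{Landau damping modes on a rough background}

We may assume that $\gamma\le1/2$. Set
\[
\delta=\tfrac1{10}\big(\gamma-\tfrac13\big),\qquad T_1=\nu^{-1/3-\delta},\qquad L=\nu^{-\delta}.
\]
Fix an integer $J\ge1+20/\delta$. Take $n\ge2J+8$ such that Theorem \ref{T1} applies with $\kappa=\delta$. That theorem then covers $[0,2T_1]$, and it gives $\|E\|_\infty\lesssim\eps$ there.

By \eqref{low}, $\|h(T_1)\|_{n/2}\lesssim\eps T_1\lesssim1$. On functions independent of $z$, this norm is equivalent to that of $H^{n/2}_\mu$. Sobolev embedding and \eqref{T1a} thus yield
\begin{equation}\label{atT1}
|\partial_{v_3}^j\bar F(T_1)|\lesssim\mu^{1/2}\quad(j\le J),\qquad\|\br v^4h_{\neq}(T_1)\|\lesssim\eps e^{-\nu^{1/3}T_1/4}.
\end{equation}
Note that $e^{-c\nu^{1/3}T_1}=e^{-cL}$ is smaller than every power of $\nu$. Our second bootstrap hypothesis is
\begin{equation}\label{boot2}
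\|E\|_\infty\le\nu^{1/3}\ \text{ on }[0,T],\qquad\|\rho_{\neq}\|\le e^{-\nu^{1/3}t/8}\ \text{ on }[T_1,T].
\end{equation}
It holds for $T=2T_1$. Under \eqref{boot2}, Lemma \ref{Lent} applies and $\bar E$ is admissible on $[T_1,T]$. Moreover $\|\rho\|_\infty\lesssim\nu^{-3}$, and hence
\begin{equation}\label{Einf}
\|E_{\neq}\|_\infty\lesssim\|\rho_{\neq}\|_{L^4}\lesssim\nu^{-3/2}e^{-\nu^{1/3}t/16}\qquad\text{on }[T_1,T].
\end{equation}

The next lemma contains all that we need to know about the background.

\begin{lemma}\label{Ldec}
Assume \eqref{boot2}, and let $q=2/(1-\delta)$. On $[T_1,T]$ we can write $h=p_1+r_1$, where $p_1$ is independent of $z$, the transform $\tilde p_1$ vanishes for $|\eta|\ge L/2$, and
\[
\|\br v^{1+\delta}p_1\|_{L^q_xL^2_v}\lesssim\nu^{\gamma-4\delta},\qquad\|\br v^4r_1\|_{L^3_xL^2_v}\lesssim\nu^2 .
\]
In addition, $\|\bar E\|_\infty\lesssim\nu^{\gamma-4\delta}$.
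\end{lemma}

\begin{proof}
Let $G=S(t,T_1)\bar F(T_1)$, $p=G-\mu$ and $r=F-G$. Then $h=p+r$, and $p$ is independent of $z$.

Write $\mu=\mu_\perp(v_\perp)\mu_\parallel(v_3)$. Lemma \ref{Lpt}, applied to $\mu_\perp^{1/2}\mu_\parallel$ and evaluated at $v_3=0$, gives $S_\perp\mu_\perp^{1/2}\lesssim_m\br{\nu v_\perp}^{-m}$. The parallel evolution of $\mu_\parallel^{1/2}$ is a Gaussian with variance in $[1,2]$. Hence \eqref{atT1} implies
\begin{equation}\label{ppt}
|p|\lesssim_m\br{\nu v_\perp}^{-m}\mu_\parallel^{1/2}.
\end{equation}
Similarly, \eqref{split} with $\ell=0$ and $\tau=t-T_1$ gives
\begin{equation}\label{peta}
|\tilde p(0,\eta)|\lesssim e^{-\eta^2(1-e^{-2\nu\tau})/2}\br{e^{-\nu\tau}\eta}^{-J}+e^{-\eta^2/2}\lesssim\br\eta^{-J}.
\end{equation}

The remainder solves $\cP_{\bar E}r=-E_{\neq}\cdot\nabla_vF$, with $r(T_1)=h_{\neq}(T_1)$. We have $\|\nabla_vF\|_{L^1}\lesssim1+\cD^{1/2}$ and $\int\cD\,dt\lesssim\nu^{-1}$. So the $L^1$ contraction, \eqref{atT1} and \eqref{Einf} give
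\[
\|r(t)\|_{L^1}\lesssim\nu^{-C}e^{-L/16}\qquad\text{on }[T_1,T].
\]
Since also $|r|\lesssim_m\br{\nu v}^{-m}$, H\"older's inequality yields
\[
\|\br v^4r\|_{L^3_xL^2_v}\lesssim\nu^{-C}\|r\|_{L^1}^{1/3}\lesssim\nu^2 .
\]
In particular, $\|\br vp\|\lesssim\nu^\gamma$ by Lemma \ref{Lent}.

Let $W=\br{v_3}^2\br{v_\perp}^{1+\delta}$. Then $W\ge\br v^{1+\delta}$, $W^{-1}\in L^2_v$, and
\[
W|p|=\big(\br{v_\perp}|p|\big)^{1-\delta}\big(\br{v_3}^{2/\delta}\br{v_\perp}^2|p|\big)^\delta .
\]
By \eqref{ppt}, the function in the last parenthesis is $O(\nu^{-3})$ in $L^\infty_xL^2_v$. Thus
\[
\|Wp\|_{L^q_xL^2_v}\lesssim\nu^{\gamma(1-\delta)-3\delta}\le\nu^{\gamma-4\delta}.
\]
As $2<q<3$ and $\bar\rho$ is a function on $\T^2$, we deduce $\|\bar E\|_\infty\lesssim\|\bar\rho\|_{L^q}\lesssim\nu^{\gamma-4\delta}$.

Finally, take $\chi\in C_c^\infty(-\frac12,\frac12)$ equal to one on $[-\frac14,\frac14]$. Put
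\[
p_1=\chi(-i\partial_{v_3}/L)p,\qquad r_1=r+(p-p_1).
\]
The cutoff is a convolution with a Schwartz kernel of width $1/L\le1$, so it preserves polynomially weighted bounds. This gives the estimate on $p_1$, and also $|p-p_1|\lesssim\br{\nu v}^{-12}$. By \eqref{peta}, $|p-p_1|\lesssim L^{1-J}\le\nu^{20}$. Hence $|p-p_1|\lesssim\nu^{10}\br{\nu v}^{-6}$, which gives the estimate on $r_1$.
\end{proof}

\begin{lemma}\label{Llate}
Under \eqref{boot2}, we have $\|\br v^2h_{\neq}(t)\|\lesssim\nu^{-8}\eps e^{-\nu^{1/3}t/4}$ on $[T_1,T]$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|_\star$ be the $L^2$ norm on $[T_1,T]$ in all variables, with weight $e^{\nu^{1/3}(t-T_1)}$. Put $A=\|\br v^4h_{\neq}(T_1)\|$. By \eqref{hneq}, with $t_0=T_1$,
\[
(1-\cK)\rho_{\neq}=\varrho_1+\varrho_2 .
\]
Here $\varrho_1$ is the density generated by the source $-\nabla_v\cdot(E_{\neq}p_1)$. The density $\varrho_2$ is generated by the datum $h_{\neq}(T_1)$ and the source $-\nabla_v\cdot(E_{\neq}r_1)_{\neq}$. Since $\|E_{\neq}\|_{L^6}\lesssim\|\rho_{\neq}\|$, estimate \eqref{p3} and Lemma \ref{Ldec} give
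\begin{equation}\label{rho2}
\|\varrho_2\|_\star\lesssim\nu^{-1}A+\nu\|\rho_{\neq}\|_\star .
\end{equation}

To estimate $\varrho_1$, divide $[T_1,T]$ into consecutive intervals $I_i$ of length $L$ (the last may be shorter). Let $g_i$ solve
\[
\cP_{\bar E}g_i=-\nabla_v\cdot(\mathbf 1_{I_i}E_{\neq}p_1),\qquad g_i(T_1)=0,
\]
so that $\varrho_1=\sum_i\rho[g_i]$. By \eqref{split}, the source at time $s$ enters the density at time $t$ only through $\tilde p_1$ at the frequencies $\ell\theta(t-s)$, $\ell\neq0$. Since $\theta(L)\ge L/2$, the density $\rho[g_i]$ is supported in $I_i'=I_i\cup I_{i+1}$.

Let $W=\br v^{1+\delta}$. We have $H^1(\T^2)\subset L^{2/\delta}(\T^2)$ and $\frac\delta2+\frac1q=\frac12$. Because $p_1$ is independent of $z$, Lemma \ref{Ldec} gives
\[
b_i:=\|WE_{\neq}p_1\|_{L^2(I_i;L^2)}\lesssim\nu^{\gamma-4\delta}\|\rho_{\neq}\|_{L^2(I_i;L^2)}.
\]
Since $\nu^{1/3}L\le1$, the energy estimate \eqref{wen} yields
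\[
\|Wg_i\|_{L^2(I_i';L^2)}\lesssim L^{1/2}\nu^{-1/2}b_i,\qquad\nu\|W\nabla_vg_i\|_{L^2(I_i';L^2)}\lesssim b_i .
\]
Now regard $g_i$ as a solution of \eqref{kin}, with $Q_0=0$ and
\[
Q=\nu\nabla_vg_i-\bar Eg_i-\mathbf 1_{I_i}E_{\neq}p_1 .
\]
By \eqref{boot2}, $\|WQ\|_{L^2(I_i';L^2)}\lesssim L^{1/2}\nu^{-1/6}b_i$. Lemma \ref{Lavg} with $\beta=\nu^{1/3}$ then gives
\[
\|\rho[g_i]\|_{L^2(I_i';L^2)}\lesssim\big(\nu^{1/6}L^{1/2}\nu^{-1/2}+L^2\nu^{-1/6}L^{1/2}\nu^{-1/6}\big)b_i\lesssim L^{5/2}\nu^{-1/3}b_i .
\]
The exponential weight varies by a bounded factor on $I_i'$. Summing over $i$, we obtain
\begin{equation}\label{rho1}
\|\varrho_1\|_\star\lesssim\nu^{\gamma-1/3-13\delta/2}\|\rho_{\neq}\|_\star\le\nu^{3\delta}\|\rho_{\neq}\|_\star .
\end{equation}

Lemma \ref{LVolt} with $(a,N)=(1,0)$, together with \eqref{rho2} and \eqref{rho1}, shows that $\|\rho_{\neq}\|_\star\lesssim\nu^{-1}A$. Finally,
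\[
\cP_{\bar E}h_{\neq}=-\nabla_v\cdot(E_{\neq}F)_{\neq},\qquad\|\br v^4E_{\neq}F\|\lesssim\nu^{-6}\|\rho_{\neq}\|,
\]
by Lemma \ref{Lent}. So \eqref{p3} gives $\|\br v^2h_{\neq}(t)\|\lesssim\nu^{-8}Ae^{-\nu^{1/3}(t-T_1)}$. We conclude by \eqref{atT1}.
\end{proof}

\subsection{Regularity and conclusion}

\begin{proof}[Proof of Theorem \ref{T2}]
For small $\nu$, Lemma \ref{Llate} improves the second bound in \eqref{boot2}. Lemma \ref{Ldec} and \eqref{Einf} improve the first, since $\gamma-4\delta>1/3$.

The solution cannot blow up while \eqref{boot2} holds. Indeed, using the dissipation and then Sobolev embedding in $x$, we have for $0\le s\le n$
\[
\frac d{dt}\|h\|_{H^s_\mu}^2\lesssim\|h\|_{H^s_\mu}^2+\nu^{-1}\|EF\|_{H^s_\mu}^2,\qquad\|EF\|_{H^s_\mu}\lesssim\big(1+\|\rho\|_\infty+\|h\|_{H^{s-1}_\mu}\big)\|h\|_{H^s_\mu}.
\]
The $H^{s-1}_\mu$ term is absent for $s=0$. Since $\rho$ is bounded, induction on $s$ bounds these norms on finite time intervals. Thus the solution is global and \eqref{boot2} holds for every $T$. Lemma \ref{Lent} gives \eqref{T2a}.

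For $t\le T_1$, estimate \eqref{T2b} is contained in \eqref{T1a}. For later times we need a crude bound on derivatives. Let $W=\br v^4$ and $A_s=\|W\br{\nabla_x}^sh\|$. We claim that
\begin{equation}\label{crude}
A_{2\sigma}(t)\lesssim\nu^{-C}\eps\qquad(t\ge T_1).
\end{equation}
Keeping the sign of the friction term in the energy estimate, we find
\[
\frac d{dt}A_0^2\le\int W^2h^2\big(-5\nu+C\br v^{-1}\big)\,dx\,dv+C\|E\|\|h\|\le-\nu A_0^2+C\nu^{-8}\eps^2,
\]
where we used \eqref{T2a} in the region $|v|\lesssim\nu^{-1}$. So $A_0\lesssim\nu^{-C}\eps$.

The Kato--Ponce inequality \cite{KP} states that
\[
\|fg\|_{H^s}\lesssim\|f\|_\infty\|g\|_{H^s}+\|\br\nabla^sf\|_{L^6}\|g\|_{L^3}.
\]
Applied for each $v$, with the pointwise bound on $F$, it gives $\|W\br{\nabla_x}^s(EF)\|\lesssim\nu^{-6}A_s$. Since $\cP_0h=-\nabla_v\cdot(EF)$, estimate \eqref{wen} with a cutoff in time yields
\[
\sup_{[t,t+1]}A_s^2+\int_t^{t+1}\|W\nabla_v\br{\nabla_x}^sh\|^2\lesssim\nu^{-C}\int_{t-1}^{t+1}A_s^2 .
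\]
The function $W\br{\nabla_x}^sh$ solves \eqref{kin} with $\|Q\|+\|Q_0\|\lesssim\|W\nabla_v\br{\nabla_x}^sh\|+\nu^{-6}A_s$. By \eqref{gain},
\[
\int_t^{t+1}A_{s+1/4}^2\lesssim\nu^{-C}\int_{t-1}^{t+1}A_s^2 .
\]
Finitely many iterations prove \eqref{crude}. With Lemma \ref{Llate}, we obtain for $t\ge T_1$
\[
\|\br{\nabla_x,t\partial_z}^\sigma\rho_{\neq}\|\lesssim\br t^\sigma\|\rho_{\neq}\|^{1/2}A_{2\sigma}^{1/2}\lesssim\nu^{-C}\br t^\sigma\eps\,e^{-\nu^{1/3}t/8}.
\]
In this range $\nu^{-C}\br t^\sigma\lesssim e^{\nu^{1/3}t/40}$, and \eqref{T2b} follows.
\end{proof}

\appendix
\section{Velocity averaging in a magnetic field}\label{App}

Both lemmas concern solutions of
\begin{equation}\label{kin}
\partial_tg+v\cdot\nabla_xg+\nabla_v\cdot(Mvg)=\nabla_v\cdot Q+Q_0 .
\end{equation}
They are magnetized variants of the averaging lemmas of \cite{GLPS,DL} and of the hypoelliptic estimate of \cite{Bou}. We follow the Fourier method of \cite{BD}. With $\eta_r=e^{rM^T}\eta+\Theta(r)^Tk$, integration along characteristics gives
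\begin{equation}\label{char}
\hat g(t,k,\eta)=\hat g(t-\tau,k,\eta_\tau)+\int_0^\tau(i\eta_r\cdot\hat Q+\hat Q_0)(t-r,k,\eta_r)\,dr .
\end{equation}

\begin{lemma}\label{Lavg}
Let $W=\br v^m$ with $m>1$, and let $1\le L\le(2\nu)^{-1}$. Suppose that $g$ solves \eqref{kin} on an interval $I$ of length at most $2L$, with $Q_0=0$ and zero initial datum. Then, for every $\beta\in(0,1]$,
\[
\|\rho[g]\|_{L^2(I;L^2)}\lesssim\beta^{1/2}\|Wg\|_{L^2(I;L^2)}+L^2\beta^{-1/2}\|WQ\|_{L^2(I;L^2)}.
\]
\end{lemma}

\begin{proof}
Extend $g$ and $Q$ by zero to earlier times. The mode $k=0$ of the density vanishes, so fix $k\ne0$ and let $\xi(r)=\Theta(r)^Tk$. Then $|\xi(r)|\le|k|r$.

On each subinterval of $[0,2L]$ of a small length depending only on $\omega_c$, the curve $\xi$ is a graph over a line, and its projection onto that line has speed $\approx|k|$. The embedding $H^m(\R^2)\subset L^\infty$ in the two orthogonal directions therefore gives, for $f=f(v)$ and $\tau_0\le2L$,
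\begin{equation}\label{trace}
\int_0^{\tau_0}|\hat f(\xi(r))|^2\,dr\lesssim\br{\tau_0}|k|^{-1}\|Wf\|_{L^2_v}^2 .
\end{equation}
Use \eqref{char} with $\eta=0$ and $\tau\le\tau_0$. By the Cauchy--Schwarz inequality and \eqref{trace}, the squared $L^2(I)$ norm of the integral term is
\[
\lesssim|k|\tau_0^3\br{\tau_0}\|WQ_k\|_{L^2_{t,v}}^2 .
\]
If $|k|\le\beta^{-1}$, take $\tau=\tau_0=2L$. The first term of \eqref{char} then vanishes, and the prefactor above is $\lesssim L^4\beta^{-1}$.

Otherwise take $\tau_0=(\beta|k|)^{-1}\le1$, so that the prefactor is $\lesssim\beta^{-1}$, and average over $\tau\in[0,\tau_0]$. By \eqref{trace}, the first term contributes
\[
\lesssim(\tau_0|k|)^{-1}\|Wg_k\|^2_{L^2_{t,v}}=\beta\|Wg_k\|_{L^2_{t,v}}^2 .
\]
Summing over $k$ completes the proof.
\end{proof}

\begin{lemma}\label{Lhyp}
Let $\Omega_R=\{|k|\le R^3,\ |\eta|\le R\}$, with $R$ large depending only on $\omega_c$. If $g$ solves \eqref{kin} on an interval $I$ with $|I|\ge8R^{-2}$, then
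\[
\int_I\|\hat g\|_{L^2(\Omega_R^c)}^2\,dt\lesssim R^{-2}\int_I\big(\|\nabla_vg\|^2+\|Q\|^2+\|Q_0\|^2\big)\,dt .
\]
The same holds with $-M$ in place of $M$. In particular, if $|I|=1$, then
\begin{equation}\label{gain}
\int_I\|\br{\nabla_x}^{1/4}g\|^2\,dt\lesssim\int_I\big(\|g\|^2+\|\nabla_vg\|^2+\|Q\|^2+\|Q_0\|^2\big)\,dt .
\end{equation}
\end{lemma}

\begin{proof}
The region $|\eta|>R$ is controlled by $R^{-1}\|\nabla_vg\|$. For $|\eta|\le R$ and $|k|>R^3$, use \eqref{char} with $\tau=\pm4R/|k|$. Since $|\tau|\le4R^{-2}\le|I|/2$, we can choose the sign on each half of $I$ so that $t-\tau\in I$.

For $|r|\le|\tau|$ we have $\eta_r=\eta+rk+O(R^{-1})$, and the Jacobian of $\eta\mapsto\eta_r$ is close to one. Hence $|\eta_\tau|\ge2R$ and $|\eta_r|\le6R$. In $L^2$, the first term of \eqref{char} is therefore $\lesssim R^{-1}\|\nabla_vg\|_{L^2(I;L^2)}$. The integral term is
\[
\lesssim R^{-2}\big(R\|Q\|_{L^2(I;L^2)}+\|Q_0\|_{L^2(I;L^2)}\big).
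\]
This proves the first estimate. To obtain \eqref{gain}, apply it on the shells $R^3<|k|\le8R^3$, multiply by $R^{3/2}$, and sum over dyadic $R$.
\end{proof}

\end{document}
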